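\documentclass{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}
\usepackage[a4paper, total={5.8in, 8in}]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Compact growth in multi-particle diffusion limited aggregation\\ at low density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In multi-particle diffusion limited aggregation, particles of density $\mu$ perform the simple exclusion process on $\Z^d$ and freeze when they try to jump onto a growing aggregate.
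Sidoravicius and Stauffer proved that the aggregate grows linearly when $d\geq2$ and $\mu$ is close to $1$, and asked what happens at small density.
We show that for every $\mu>0$ and all sufficiently large $d$, the aggregate almost surely grows at positive speed in all directions.
By time $t$ it has absorbed every particle in a ball of radius proportional to $t$, and its density in that ball tends to $\mu$.
It suffices that $\mu\geq C(\log d)^3/d$ for a universal constant $C$.
\end{abstract}

\section{Introduction}

Fix $\mu\in(0,1)$ and let an aggregate grow on $\Z^d$ as follows.
At time $0$ the aggregate is the origin, and every other site independently holds one \emph{free particle} with probability $\mu$.
A free particle attempts to jump to each neighbouring site at rate $1/2$.
The attempt is ignored if that site holds another free particle.
If the site belongs to the aggregate, the particle stays where it is forever and its own site joins the aggregate.
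This process is \emph{multi-particle diffusion limited aggregation} (MDLA) with exclusion \cite{RM,Voss}.
We write $\A_t$ for the aggregate at time $t$.

MDLA models deposition from a solution that is used up as the deposit grows.
A solid deposit needs more mass than the solution holds, so it can only advance diffusively.
This is what happens for $d=1$, at every $\mu<1$ \cite{CS}.
To advance at positive speed, the aggregate has to stay porous enough to live on the particles it finds.
Can it do so when $\mu$ is small?
If it can, does it grow a few long arms, or does it spread through a whole ball?

Sidoravicius and Stauffer \cite{SS} proved linear growth for $d\geq2$ and $\mu$ close to $1$, and raised the question of positive speed for arbitrary $\mu>0$.
We prove that, for each $\mu>0$, the speed is positive in all directions in all but finitely many dimensions (Theorem~\ref{thm:main}).

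There are two main obstacles.
First, the model is not monotone.
Extra growth behind a tip screens the tip, and a slow period empties the region ahead of it and so causes further delay.
Second, the free particles have no explicit law given the history of the aggregate.
At high density these problems can be treated as rare defects in a first passage percolation process.
At low density there is no such process to perturb.

\subsection{Our results}

Let $|\cdot|$ denote the Euclidean norm, and let $B(z,r)$ be the set of sites at distance less than $r$ from $z\in\mathbb{R}^d$.

\begin{theorem}
\label{thm:main}
There is a universal constant $C_*$ such that the following holds whenever $d\geq2$ and
\begin{equation}
\label{eq:hyp}
C_*\frac{(\log d)^3}{d}\leq\mu<1.
\end{equation}
There are constants $v,v'\in(0,\infty)$, depending on $d$ and $\mu$, such that almost surely:
\begin{enumerate}[label=(\roman*)]
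\item for all large $t$, every site of $B(0,vt)$ is within distance $t^{1/(2d)}$ of $\A_t$, and $\A_t\subset B(0,v't)$;
\item for all large $t$, there is no free particle in $B(0,vt)$ at time $t$;
\item $|\A_t\cap B(0,vt)|\,/\,|B(0,vt)|\to\mu$ as $t\to\infty$.
\end{enumerate}
\end{theorem}

In particular $|\A_t|$ is of order $t^d$.
So the aggregate is compact rather than fractal at large scales, even though most sites in it region of growth stay vacant when $\mu$ is small.

Theorem~\ref{thm:main} follows from a bound on the time needed to approach a given point.

\begin{theorem}
\label{thm:point}
Assume \eqref{eq:hyp}. There are $C,c>0$, depending on $d$ and $\mu$, such that for all $z\in\Z^d$ with $|z|$ large,
$$
\PP\left(\dist\big(z,\A_{C|z|}\big)>|z|^{1/(2d)}\right)\leq e^{-|z|^c}.
$$
\end{theorem}

\begin{remark}
Condition \eqref{eq:hyp} forces $d$ to be large, and we make no attempt to optimise $C_*$.
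Our results say nothing new about $d=2$ or $d=3$, and they do not reach every density in any one dimension.
The following form of the question of \cite{SS} therefore remains open.
\end{remark}

\begin{conjecture}
The conclusions of Theorem~\ref{thm:main} hold for all $d\geq2$ and all $\mu\in(0,1)$.
\end{conjecture}

\subsection{Related work}

The closest result is that of Sidoravicius and Stauffer \cite{SS}.
For $d\geq2$ they found $\mu_0<1$ such that, for $\mu>\mu_0$ and with positive probability, the aggregate together with the regions it encloses contains a linearly growing ball.
Their proof is a coupling with a competing first passage percolation process, and needs the holes to be very sparse.
We know of no published proof of linear growth for the exclusion model outside this perturbative regime.

In another version of MDLA, the particles are independent random walks started from a Poisson configuration.
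For $d=1$, growth is diffusive below density $1$ \cite{KS} and linear above it \cite{Sly}; the critical case is treated in \cite{ENS}.
For $d\geq2$, Sly \cite{Sly} proved linear growth of the diameter above density $1$, and sketched an improvement to $(3d-1)/(4d-2)$.
He expected that this threshold could be made to vanish as $d\to\infty$, and recorded Eldan's conjecture that growth is linear at every density.
That argument concerns only the coordinate directions, and it uses the fact that the particles ahead of the front remain Poisson given its history.
For recent variants of the model, see \cite{CPZ,PWZ}.

The key idea of our proof comes from Finn and Stauffer \cite{FS}, who showed that the slower of two competing types can survive on a tree.
They first build exponentially many \emph{highways}.
These then pay for a \emph{spine}, a path so favourable that it is very unlikely to start from any given place.
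A lattice has no exponential growth, but in high dimension the screening of a tip provides the same abundance.
To screen a tip from depth $j$, the aggregate needs a number of sites exponential in $j$.
That many sites pay for a spine that climbs $j$ levels almost at once and overtakes the tip.

Several other ingredients are borrowed.
From \cite{Sly} we take the ideas of counting only particles that have stayed ahead of the front, and of raising the speed gradually through a sequence of scales.
A dichotomy between sparse and crowded upper layers appears in the work of Benjamini and Yadin \cite{BY} on DLA in cylinders.
Letting particles walk on after they freeze is a device of Lawler, Bramson and Griffeath \cite{LBG}.
Our concentration bound is a form of Liggett's comparison between exclusion and independent walks \cite[Chapter VIII]{Lig}.

\subsection{Overview of paper}

Section~\ref{sec:prelim} constructs the model and fixes notation.
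Section~\ref{sec:single} uses spines to show that the aggregate outruns diffusion at any one large scale.
Section~\ref{sec:multi} combines the scales and proves both theorems.
Two estimates on random walks are proved in the appendix.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Construction of the model}

Give each edge of $\Z^d$ an independent Poisson clock of rate $1/2$.
Place a label on every site, and exchange the labels at the two ends of an edge whenever its clock rings.
Let $X^b_t$ be the position at time $t$ of the label that starts at $b$.
Each $X^b$ is a continuous-time simple random walk.

A \emph{state} is a pair $(\A,\eta)$, where $\A\subset\Z^d$ is finite and non-empty, and $\eta\in\{0,1\}^{\Z^d}$ vanishes on $\A$.
Given an initial state, call the labels that start on $\{\eta=1\}$ \emph{particles}.
A particle is \emph{free} until it first jumps from some site $y$ to a site of the aggregate.
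At that moment $y$ is added to the aggregate and the particle becomes a \emph{ghost}.
A ghost keeps following the clocks but has no further effect.

Let $\eta_t$ be the indicator of the positions of the free particles.
No free particle is ever on the aggregate, and $(\A_t,\eta_t)$ is the Markov process described in the introduction.
Each new site is joined to the aggregate by a ringing edge.
So $\A_t$ is contained in the Richardson growth model built from the same clocks, which grows linearly \cite{Rich}.
This gives the upper bound in Theorem~\ref{thm:main}(i).

We use two consequences of the construction repeatedly.
A particle whose path has avoided the aggregate is still free.
A particle that jumps onto the aggregate has by then added a site of its own path, and different particles add different sites.

\subsection{Random walks}

From now on we assume \eqref{eq:hyp} with $C_*$ large, so that $d$ exceeds any universal constant we need.
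Set $\kappa=1/(2d)$.
Our estimates involve a large parameter $R$.
A quantity is \emph{negligible} if it is at most $e^{-R^c}$ for all large $R$, where $c>0$ and the threshold for $R$ depend only on $d$ and $\mu$.
Constants in $O(\cdot)$ may also depend on $d$ and $\mu$.

Let $X$ be the continuous-time walk above, with transition probabilities $p_t(x,y)=O(t^{-d/2})$.
For a unit vector $\nu$, the process $Y_t=\langle X_t-X_0,\nu\rangle$ is a martingale with jumps at most $1$, and $Y_t^2-t$ is a martingale.
Doob's inequality applied to $e^{\lambda Y}$ gives
\begin{equation}
\label{eq:exp}
\PP\Big(\max_{\sigma\leq t}Y_\sigma\geq L\Big)\leq e^{-\lambda L+\lambda^2t}\qquad\mbox{for }0<\lambda\leq1.
\end{equation}
Hence, with $\delta=\kappa^2/1000$ and except with negligible probability,
\begin{equation}
\label{eq:disp}
|X_t-X_0|\leq R^{\delta}\sqrt{t+1}\qquad\mbox{for all }t\leq R^3.
\end{equation}
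By Donsker's theorem for $X$, there is a universal $c_0\in(0,1)$ such that, for all $\ell$ large in terms of $d$ and all $\nu$,
\begin{equation}
\label{eq:small}
\PP\Big(\max_{t\leq400\ell^2}|Y_t|\leq\ell/4\Big)\geq c_0.
\end{equation}
Fix a universal $K\geq2402$ with $\sum_{l\geq1}e^{-Kl/4}\leq c_0/4$, and set $\rho=c_0\mu/10$.

We measure the density of free particles with the heat kernel.

\begin{definition}[Supplied state]
A state $(\A,\eta)$ is \emph{$(\ell,m)$-supplied around} $z\in\mathbb{R}^d$ if
$$
\sum_b p_\ell(y,b)\,\eta(b)\geq m\qquad\mbox{for all sites $y$ with }|y-z|\leq\dist(z,\A)-\ell.
$$
\end{definition}

Thus depletion is confined to a layer of width $\ell$ in the largest empty ball around $z$.
Once $z$ is fixed, we write $r(t)=\dist(z,\A_t)$.

\section{Growth at a single scale}
\label{sec:single}

Throughout this section, fix $z\in\mathbb{R}^d$ and $\ell\in[R^{\kappa^2/20},R^{\kappa/10}]$, and set
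$$
T=200\ell^2,\qquad \Lambda=\frac{80\ell}{c_0\rho}.
$$
Our goal is the following estimate.

\begin{proposition}
\label{prop:period}
Suppose that $R^\kappa\leq r(0)\leq R$ and that the initial state is $(\ell,\rho)$-supplied around $z$.
Then, except with negligible probability, $r(T)\leq r(0)-K\ell$.
\end{proposition}

\subsection{Roadmap of proof of Proposition~\ref{prop:period}}

Particles reach the boundary of the empty ball at a rate of order $1/\Lambda$ per unit area.
Over time $T$, this is only enough for a solid layer of thickness of order $\mu\ell$.
We must show that the point of the aggregate closest to $z$, which we call the \emph{tip}, moves much faster than a solid front would.

Below the tip we place about $d/\log d$ levels, and we call level $j$ \emph{heavy} if the aggregate has $d^{5j}$ sites above it.
In Section~\ref{sec:gates} we define a funnel leading to the tip.
It collects far more than the tip's share of the flux, because it admits paths that first dip through all the levels.
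In Section~\ref{sec:supply} we show that enough particles are available to use such paths.

The aggregate may intercept these particles, but each one it intercepts becomes a ghost.
A ghost created deep in the funnel is very unlikely to walk on to the tip.
So if a particle's path reaches the tip, then either the tip has advanced or a great many ghosts were created, and some level is heavy.
In Section~\ref{sec:spines} we prove this, and show that a heavy level quickly makes the level above it heavy.
The resulting spine overtakes the tip.
No upper bound on the growth of the aggregate is needed, which is how we avoid the lack of monotonicity.

\subsection{Levels and gates}
\label{sec:gates}

Fix a site $x$, which will be the tip, with $r:=|x-z|\geq R^\kappa/2$.
Let $\nu=(z-x)/r$ and define the \emph{height} $h(y)=\langle y-x,\nu\rangle$.
Since $|y-z|^2=r^2-2rh(y)+|y-x|^2$, we have
\begin{equation}
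\label{eq:ball}
|y-z|\leq r-h(y)+\frac{|y-x|^2}{2r}.
\end{equation}
The spacing of the levels depends on $\nu$.

\begin{lemma}
\label{lem:dir}
There are a number $s\in[\frac{1}{4\sqrt d},\frac12]$ and a set $I$ of unit lattice vectors such that $\langle e,\nu\rangle\geq2s$ for all $e\in I$, and $|I|s^2\geq1/(8\log d)$.
\end{lemma}

\begin{proof}
By symmetry, assume $\nu_1\geq\dots\geq\nu_d\geq0$.
The coordinates with $\nu_i\geq1/(2\sqrt d)$ have squares summing to at least $3/4$.
As $\sum_{i\leq d}1/(2i\log d)<3/4$, one of them satisfies $i\nu_i^2\geq1/(2\log d)$.
Take $s=\nu_i/2$ and $I=\{e_1,\dots,e_i\}$.
\end{proof}

Fix such $s$ and $I$, and an element $e^*\in I$.
Let $n=\lfloor d/100\rfloor$ and $k=\lfloor n/(10\log d)\rfloor$.

\begin{definition}[Heavy level]
For $0\leq j\leq k$, let
$$
L_j=\big\{y\in B\big(x,(k+1-j)\ell\big):h(y)>(1-j)s\big\}.
$$
Level $j$ is \emph{heavy} at time $t$ if $|\A_t\cap L_j|\geq d^{5j}$.
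\end{definition}

A heavy level stays heavy.
If level $0$ is heavy, then the aggregate has a site of height greater than $s$ within distance $d\ell$ of $x$.
Since $r\geq\ell^{10}/2$, inequality \eqref{eq:ball} then gives $r(t)\leq r-s/2$.

Let $q(y)$ be the probability that the walk started from $y$ ever visits $x$.
The \emph{funnel} is
$$
U_0=\left\{y:\ h(y)>(2-k)s\ \mbox{ and }\ q(y)\leq d^{\,10(h(y)/s-2)}\right\}.
$$
It contains every site of height at least $2s$, and it does not contain $x$.
For $1\leq j\leq k$, let $U_j=\{y:h(y)>(2-j)s\}$.

\begin{definition}[Gate]
A \emph{gate} at $x$ consists of a finite set $V$, a directed edge $(y,y')$ leading out of $V$, and a weight $u$, of one of the following types.
\begin{itemize}
\item Type $0$: $V=U_0\cap B(x,\ell)$, $(y,y')=(x+e,x)$ with $e\in I$, and $u=c_1sd/(\log d)^2$.
\item Type $j$, for $1\leq j\leq k$: $V=L_{j-1}$, $y'\in L_j\setminus L_{j-1}$, $y=y'+e^*$, and $u=s/2$.
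\end{itemize}
Here $c_1\in(0,1)$ is the universal constant provided by the next lemma.
\end{definition}

In every case $h(y)<2$, and $V$ coincides with $U_j$ within distance $\ell-1$ of $y$.

\begin{lemma}
\label{lem:escape}
For a gate of type $j$ and any $a\geq2d$, the walk started from $y$ reaches $\{h\geq a\}$ before leaving $U_j$ with probability at least $u/a$.
\end{lemma}

\begin{proof}
Call this probability $P$, and stop the walk when it leaves $U_j\cap\{h<a\}$.

For $j\geq1$, the function $h-(2-j)s$ exceeds $s$ at $y$.
At the stopping point it is at most $2a$, and it is non-positive unless height $a$ was reached.
Optional stopping gives $P\geq s/(2a)$.

For $j=0$, consider $H=h-(2-k)s$, so that $H(y)\geq ks$.
Let $\pi$ be the probability of stopping at a site with $H>0$ that violates the condition on $q$.
Such a site has $h<2s$, and hence $H<ks$.
Optional stopping gives $ks\leq2aP+ks\pi$.
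As $k\geq d/(2000\log d)$, it remains to show that $1-\pi\geq1/(600\log d)$.

Let $(S_m)$ be the jump chain of the walk, and let $\gamma=s/(10\log d)$.
Suppose that for all $m\geq0$,
\begin{equation}
\label{eq:two}
h(S_m)\geq h(S_0)-\gamma m\qquad\mbox{and}\qquad q(S_m)\leq e^{-\min(m,n)}.
\end{equation}
For $m\leq n$, the first inequality gives $d^{10(h(S_m)/s-2)}\geq e^{-m}$.
For $m>n$ and $H(S_m)>0$, we have $d^{10(h(S_m)/s-2)}\geq d^{-10k}\geq e^{-n}$.
So on \eqref{eq:two} the condition on $q$ is never violated at a site with $H>0$.

The increments of $h(S_m)$ are symmetric with variance $1/d$, and $1/(d\gamma^2)\leq N:=(40\log d)^2$.
By symmetry and Chebyshev's inequality, the random walk $W_m=h(S_m)-h(S_0)+\gamma m$ satisfies $\PP(W_m<0)\leq\min(1/2,N/m)$.
The Sparre Andersen identity \cite[Section XII.7]{Feller} now gives
$$
\PP(W_m\geq0\mbox{ for all }m)=\exp\Big(-\sum_{m\geq1}\frac{\PP(W_m<0)}{m}\Big)\geq\frac{e^{-5/2}}{\sqrt N}\geq\frac{1}{500\log d}.
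$$
By Lemma~\ref{lem:highd}, the second inequality in \eqref{eq:two} fails for some $m$ with probability at most a universal multiple of $d^{-1/2}$.
The bound on $1-\pi$ follows.
\end{proof}

\subsection{Supply of particles}
\label{sec:supply}

Given a gate and $\tau>0$, let $g(b)$ be the probability that the walk started from $b\in V$ first leaves $V$ along the edge $(y,y')$, at a time in $[\tau/2,\tau]$.
Set $g=0$ outside $V$.
We say the gate is \emph{$\tau$-open} at time $t$ if
$$
\sum_b\eta_t(b)\,g(b)\geq u\tau/\Lambda.
$$
The left side is the conditional mean number of currently free particles that will pass through the gate in this way, whether or not they become ghosts first.

\begin{lemma}
\label{lem:supply}
Under the assumptions of Proposition~\ref{prop:period}, the following holds except with negligible probability.
Let $x$ be a site with $r(0)-K\ell\leq|x-z|\leq r(0)$, and let $t\in[T/2,T]$ and $\tau\in[\ell^{2/3},\ell^{3/2}]$ be integers.
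If $r(t)>|x-z|-1$, then every gate at $x$ is $\tau$-open at time $t$.
\end{lemma}

\begin{proof}
The number of choices of $x$, $t$, $\tau$ and the gate is polynomial in $R$, so we may fix them.
Write $r=|x-z|$ and
$$
Z=\sum_{b:\,\eta_0(b)=1}g(X^b_t)\,\mathbf{1}\big\{X^b[0,t]\subset B(z,r-1)\big\}.
$$
If $r(t)>r-1$, the particles contributing to $Z$ are free at time $t$.
So it suffices to bound $Z$ from below.
By reversibility,
\begin{equation}
\label{eq:EZ}
\E Z=\frac12\int_{\tau/2}^{\tau}\PP_y\Big(X[0,\sigma]\subset V,\ X[\sigma,\sigma+t]\subset B(z,r-1),\ \eta_0(X_{\sigma+t})=1\Big)\,d\sigma.
\end{equation}

Let $j$ be the type of the gate and let $a=\ell^{1/4}$.
We ask the walk from $y$ to do three things in succession.
\begin{enumerate}
\item It reaches height $a$ before leaving $U_j$.
This has probability at least $u/a$, by Lemma~\ref{lem:escape}.
\item It then reaches height $4\ell$ before going below height $2$, and does so within time $T/4$.
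By optional stopping, it leaves $\{2\leq h<4\ell\}$ at the top with probability at least $(a-2)/(4\ell+1)$, and the mean exit time is at most $4\ell a$.
By Markov's inequality, this step has probability at least $a/(8\ell)$.
\item It then stays above height $3\ell$ for time $2T$.
This has probability at least $c_0$, by \eqref{eq:small}.
\end{enumerate}
All three happen with probability at least $c_0u/(8\ell)$.
The mean time to leave a slab of width $2a$ is $O(\ell^{1/2})$, uniformly in the starting point, so the first step lasts longer than $\tau/2$ with negligible probability.
By \eqref{eq:disp}, we may also assume that the walk stays within distance $\ell-1$ of $y$ up to time $\tau$, and within distance $\ell^2$ of $x$ up to time $2T$.

On this event $X[0,\sigma]\subset V$, because $U_j$ contains $\{h\geq2\}$.
By \eqref{eq:ball}, the walk lies in $B(z,r-1)$ from time $\sigma$ to time $\sigma+t-\ell$.
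At the latter time it is in the third step, so it lies in $B(z,r-2\ell)$.
We apply the Markov property there.
As the initial state is supplied, $\eta_0(X_{\sigma+t})=1$ with conditional probability at least $\rho$.
The chance of leaving $B(z,r-1)$ in the remaining time $\ell$ is negligible.
The integrand in \eqref{eq:EZ} is therefore at least $c_0\rho u/(10\ell)$, and $\E Z\geq2u\tau/\Lambda$.

Finally, $\max g=O(\tau^{1-d/2})=O(1/\ell)$, while $\E Z$ is at least of order $\ell^{-1/3}$.
By Lemma~\ref{lem:chernoff}, $\PP(Z\leq\E Z/2)$ is negligible.
\end{proof}

\subsection{Construction of spines}
\label{sec:spines}

Set
$$
\Delta=\frac{80\Lambda(\log d)^3}{c_1d},\qquad\tau_0=\lceil s\Delta\rceil,\qquad\tau_1=\lceil\Lambda d^{-4}\rceil.
$$
Both $\tau_0$ and $\tau_1$ are of order $\ell$, and $\tau_0+k\tau_1\leq2s\Delta$.
We choose $C_*$ so large that
\begin{equation}
\label{eq:Delta}
\Delta\leq\ell/K.
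\end{equation}
This is possible because $\Delta/\ell$ is a universal multiple of $(\log d)^3/(\mu d)$.

The next two lemmas apply to an arbitrary initial state.
The first produces the many sites that play the part of the highways.

\begin{lemma}
\label{lem:heavy}
Suppose that $x\in\A_0$ and that all gates of type $0$ are $\tau_0$-open at time $0$.
Then some level is heavy at time $\tau_0$ with probability at least $1-e^{-5}-4d^{-4}$.
\end{lemma}

\begin{proof}
Let $V=U_0\cap B(x,\ell)$.
Let $Z$ count the particles that first leave $V$ through a gate of type $0$, at a time in $[\tau_0/2,\tau_0]$.
By Lemma~\ref{lem:dir},
$$
\E Z\geq|I|\cdot\frac{c_1sd}{(\log d)^2}\cdot\frac{s\Delta}{\Lambda}=80|I|s^2\log d\geq10.
$$
So $\PP(Z=0)\leq e^{-5}$ by Lemma~\ref{lem:chernoff}.

Suppose that $Z\geq1$ and that no level is heavy at time $\tau_0$.
A counted particle jumps from some $x+e$ onto $x\in\A_0$.
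It was not free just before that jump, since otherwise $x+e$ would be added and level $0$ would be heavy.
So it became a ghost earlier, by jumping onto a site of the aggregate in $V$, and it visited $x$ afterwards.

Let $\mathcal{G}$ be the set of particles that become ghosts by jumping onto a site of $V$, at a moment when no level is heavy.
For $b\in\mathcal{G}$, write $y_b$ for that site.
By the strong Markov property at the time $b$ becomes a ghost, the event of the previous paragraph has probability at most $\E\sum_{b\in\mathcal{G}}q(y_b)$.

We bound this sum deterministically.
A given site equals $y_b$ for at most $2d$ particles, since each of them adds a different neighbour of it.
While no level is heavy, each site $y$ of the aggregate in $V$ satisfies $(1-j)s<h(y)\leq(2-j)s$ for some $1\leq j\leq k$.
Such a site lies in $L_j$, so there are fewer than $d^{5j}$ of them.
It also lies in the funnel, so $q(y)\leq d^{-10j}$.
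Hence
$$
\sum_{b\in\mathcal{G}}q(y_b)\leq2d\sum_{j\geq1}d^{5j}d^{-10j}\leq4d^{-4}.\qedhere
$$
\end{proof}

The second lemma spends these sites on very fast upward growth.

\begin{lemma}
\label{lem:spine}
Suppose that level $j\geq1$ is heavy at time $0$ and that all gates of type $j$ are $\tau_1$-open at time $0$.
Then level $j-1$ is heavy at time $\tau_1$ with probability at least $1-e^{-\sqrt d/128}$.
\end{lemma}

\begin{proof}
We may assume that level $j-1$ is not heavy at time $0$.
Then at least $d^{5j}/2$ gates of type $j$ have $y'\in\A_0$.
Let $Z$ count the particles that first leave $L_{j-1}$ through one of these gates, at a time in $[\tau_1/2,\tau_1]$.
Each of them adds its own site of $L_{j-1}$ to the aggregate, so $|\A_{\tau_1}\cap L_{j-1}|\geq Z$.
Moreover,
$$
\E Z\geq\frac{d^{5j}}{2}\cdot\frac s2\cdot d^{-4}\geq\frac{\sqrt d}{16}\,d^{5(j-1)}\geq2d^{5(j-1)}.
$$
The result follows from Lemma~\ref{lem:chernoff} with $\varepsilon=1/2$.
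\end{proof}

\subsection{Proof of Proposition~\ref{prop:period}}

\begin{proof}
Starting at time $\lceil T/2\rceil$, we make consecutive \emph{attempts}.
At the start of an attempt, let $x$ be a site of the aggregate closest to $z$, chosen by a fixed rule.
This determines $s$, the levels and the gates.
The attempt consists of a phase of length $\tau_0$, which uses the gates of type $0$, followed by $k$ phases of length $\tau_1$, which use the types $k,k-1,\dots,1$ in turn.
We stop when $r(t)\leq r(0)-K\ell$, or when the next attempt would end after time $T$.

Say that an attempt \emph{wins} if $r(t)$ decreases by at least $s/2$ during it.
It also wins if, at the start of some phase, a gate used in that phase is not open for the length of the phase.
Apply Lemma~\ref{lem:heavy} to the first phase, and Lemma~\ref{lem:spine} to each later phase that starts with its level heavy.
If none of these applications fails, level $0$ is heavy at the end.
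So, given the past, an attempt wins with probability at least
$$
1-e^{-5}-4d^{-4}-ke^{-\sqrt d/128}\geq\tfrac12.
$$
On the event of Lemma~\ref{lem:supply}, a gate can fail to be open only after $r(t)$ has decreased by $1$ during the attempt.
On that event, every winning attempt therefore decreases $r(t)$ by at least $s/2$.

Let $s_i$ be the value of $s$ in attempt $i$.
There are $O(\ell)$ attempts, so by Azuma's inequality, except with negligible probability,
$$
\sum_is_i\mathbf{1}\{\mbox{attempt $i$ wins}\}\geq\tfrac12\sum_is_i-\ell.
$$
Suppose that $r(T)>r(0)-K\ell$.
Then the attempts fill a time of at least $100\ell^2-O(\ell)$, and attempt $i$ lasts at most $2s_i\Delta$.
By \eqref{eq:Delta}, $\sum_is_i\geq40K\ell$.
Outside the two negligible events, $r(t)$ has then decreased by at least $(20K\ell-\ell)/2\geq K\ell$, a contradiction.
\end{proof}

\section{Growth at positive speed}
\label{sec:multi}

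Proposition~\ref{prop:period} gives a speed of order $1/\ell$, and $\ell$ must grow with $R$ to keep failures negligible.
To obtain a speed that does not depend on $R$, we first show that the depleted layer shrinks as the aggregate advances.
We then cross a large ball by crossing many smaller ones, each placed at the current tip.
The smaller crossings need only be controlled in expectation.

For $R\geq3$, let
$$
w(R)=R^{\kappa/10},\qquad m(R)=\mu\left(1-\frac{1}{\log R}\right).
$$

\begin{definition}[Ready point]
A point $z\in\mathbb{R}^d$ is \emph{ready} in a state $(\A,\eta)$ if the state is $(w(R),m(R))$-supplied around $z$, where $R=\dist(z,\A)$.
\end{definition}

\subsection{Controlling depletion}

Suppose that $z$ is ready at time $0$, with $r(0)=R$ large.
Write $w=w(R)$, $R'=R^\kappa$ and $w'=w(R')$.
Define scales and times by
$$
\ell_i=\max\left\{2^{-(i-1)/w}w,\ \sqrt{w'}\right\},\qquad t_i=200\left(\ell_1^2+\dots+\ell_i^2\right),\qquad t_0=0.
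$$
Each $\ell_i$ is in the range allowed in Section~\ref{sec:single}, and $\ell_{i+l}\geq\ell_i/2$ for $0\leq l\leq w$.
We call $[t_{i-1},t_i)$ the $i$-th \emph{period}.
It is \emph{good} if $r(t_i)\leq r(t_{i-1})-K\ell_i$.

\begin{lemma}
\label{lem:deplete}
Except with negligible probability, the following holds for every $i\geq1$ such that the first $i$ periods are good and $r(t_i)\geq R'$.
\begin{enumerate}[label=(\alph*)]
\item The state at time $t_i$ is $(\ell_{i+1},\rho)$-supplied around $z$.
\item If $\ell_i=\sqrt{w'}$, it is also $(w',m(R'))$-supplied around $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D=\ell_{i+1}$ in case (a) and $D=w'$ in case (b), so that $\ell_i/2\leq D\leq\ell_i^2$.
For $0\leq j\leq i$, write $\Sigma_j=\ell_{j+1}+\dots+\ell_i$.
Fix $i$, a possible value $r\geq R'$ of $r(t_i)$ with $r+K\Sigma_0\leq R$, and a site $y$ with $|y-z|\leq r-D$.
The number of such choices is polynomial in $R$.
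Define
$$
Z=\sum_{b:\,\eta_0(b)=1}p_D\big(y,X^b_{t_i}\big)\,\mathbf{1}\big\{X^b\mbox{ stays in }B(z,r+K\Sigma_j)\mbox{ during period $j$, for }1\leq j\leq i\big\}.
$$
If the first $i$ periods are good and $r(t_i)=r$, then $r(t_j)\geq r+K\Sigma_j$ for every $j$.
The particles contributing to $Z$ are then free at time $t_i$, so it suffices to bound $Z$ from below.

We compute $\E Z$ by running a walk $X$ from $y$ for time $D$, and then backwards through the periods $i,\dots,1$.
It finishes period $j$ at time $\theta_j=D+t_i-t_{j-1}\leq400\ell_j(\ell_j+\Sigma_j)$.
Let $\Gamma$ be the event that
$$
|X_t-z|\leq r+K\Sigma_j-\ell_j/8\qquad\mbox{for all }1\leq j\leq i\mbox{ and }t\leq\min(\theta_j,\theta_1-w).
$$
On $\Gamma$, the walk is within distance $R-w$ of $z$ at time $\theta_1-w$.
As $z$ is ready, it then ends on a particle with conditional probability at least $m(R)$.
It leaves $B(z,r+K\Sigma_1)$ in the last $w$ units of time with negligible probability.
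Hence $\E Z\geq m(R)\PP(\Gamma)$, up to a negligible error.

Let $Y_t$ be the component of $X_t-y$ in the direction of $y-z$, which is arbitrary if $y=z$.
As in \eqref{eq:ball},
$$
|X_t-z|\leq r-D+\max(Y_t,0)+\frac{|X_t-y|^2}{2(r-D)}.
$$
On the event \eqref{eq:disp}, the last term is at most $(\ell_j+\Sigma_j)/8$ for $t\leq\theta_j$, because $\ell_j\leq R^{\kappa/10}$ and $r\geq R^\kappa$.
For $j<i$ we have $\ell_j\leq2\Sigma_j$.
So $\Gamma$ occurs if \eqref{eq:disp} holds and
\begin{equation}
\label{eq:barrier}
\max_{t\leq400\ell_i^2}Y_t\leq D-\ell_i/4,\qquad\max_{t\leq\theta_j}Y_t\leq D+(K-1)\Sigma_j\quad\mbox{for }1\leq j<i.
\end{equation}

Apply \eqref{eq:exp} with $\lambda=1/\ell_j$, using $\theta_j\leq1200\ell_j\Sigma_j$ and $K\geq2402$.
The condition for a given $j<i$ fails with probability at most $\exp(-D/\ell_j-K\Sigma_j/(2\ell_j))$.
If $i-j\leq w$, then $\ell_j\leq2\ell_i$ and $\Sigma_j\geq(i-j)\ell_j/2$.
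Otherwise $\Sigma_j\geq\lfloor w\rfloor\ell_j/2$.
Since $i\leq R$, the total failure probability over $j<i$ is at most
$$
e^{-D/(2\ell_i)}\sum_{l\geq1}e^{-Kl/4}+Re^{-w}\leq\frac{c_0}{4}e^{-D/(2\ell_i)}+Re^{-w}.
$$

In case (a), the first condition in \eqref{eq:barrier} has probability at least $c_0$, by \eqref{eq:small}.
So $\PP(\Gamma)\geq c_0/2$ and $\E Z\geq2\rho$.
In case (b) we have $D=\ell_i^2$, and the first condition fails with negligible probability, by \eqref{eq:exp}.
So $\E Z\geq m(R)$ up to a negligible error.

As $p_D=O(D^{-d/2})$, Lemma~\ref{lem:chernoff} gives $Z\geq(1-1/\log R)\E Z$ except with negligible probability.
This proves (a).
It also proves (b), since $m(R')=\mu(1-2d/\log R)$.
\end{proof}

Let $\mathcal{E}$ be the event that the conclusion of Lemma~\ref{lem:deplete} holds and that every period starting with $r(t)\geq R'$ is good.
The state at time $0$ is $(\ell_1,\rho)$-supplied, and there can be at most $R$ good periods.
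We consider the first period that is not good, and apply Proposition~\ref{prop:period} at its start, using Lemma~\ref{lem:deplete}(a).
This gives
\begin{equation}
\label{eq:E}
\PP(\mathcal{E}^c)\mbox{ is negligible.}
\end{equation}

\subsection{Proof of Theorem~\ref{thm:point}}

For a point $z$ at initial distance $R$ from the aggregate, let $\mathcal{T}_z$ be the first time at which $\dist(z,\A_t)\leq R^\kappa$.

\begin{proposition}
\label{prop:cross}
There is $C=C(d,\mu)$ such that $\PP(\mathcal{T}_z>CR)$ is negligible, uniformly over initial states and ready points $z$ with $\dist(z,\A_0)=R$.
\end{proposition}

\begin{proof}
Let $F(R)$ be the supremum of $\E\min(\mathcal{T}_z,R^2)/R$ over such states and points.
Trivially $F(R)\leq R$.
We first show that $F$ is bounded.

Let $R$ be large, and let $t_*$ be the first $t_i$ with $\ell_i=\sqrt{w'}$.
Then $t_*=O(w^3\log w)$, so $t_*\leq R^{1/2}$.
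From time $t_*$ we run \emph{rounds} for as long as $r(t)>R'$.
Each round starts at the end of a period.
At its start, let $x$ be a site of the aggregate closest to $z$, and let $z'$ be the point of the segment from $x$ to $z$ at distance $R'$ from $x$.
We wait until the aggregate comes within distance $(R')^\kappa$ of $z'$, or until time $(R')^2$ has passed, whichever happens first.
The round ends with the period in which this occurs.
These periods have length $200w'\leq\sqrt{R'}$.

At the start of a round, $z'$ is at distance exactly $R'$ from the aggregate.
Any site within distance $R'-w'$ of $z'$ is within distance $r(t)-w'$ of $z$.
So on $\mathcal{E}$, Lemma~\ref{lem:deplete}(b) shows that $z'$ is ready.

On $\mathcal{E}$, every round either brings $r(t)$ down to $R'$ or decreases it by at least $R'-(R')^\kappa$.
If the aggregate approaches $z'$, this is the triangle inequality.
If time runs out, the round contains at least $(R')^2/(200w')\geq R'$ good periods.
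The number of rounds is therefore at most
$$
N=\left\lceil\frac{R}{R'-(R')^\kappa}\right\rceil\leq\left(1+\frac{3}{\sqrt{R'}}\right)\frac{R}{R'}.
$$

Let $\xi_l$ be the length of round $l$ if that round takes place and its point $z'$ is ready at its start, and let $\xi_l=0$ otherwise.
Then $0\leq\xi_l\leq2(R')^2$.
By the strong Markov property, the conditional mean of $\xi_l$ given the past is at most $R'F(R')+\sqrt{R'}$.
We also have
\begin{equation}
\label{eq:rounds}
\mathcal{T}_z\leq t_*+\xi_1+\dots+\xi_N\qquad\mbox{on }\mathcal{E}.
\end{equation}
Taking expectations and using \eqref{eq:E}, we find $R_0$ such that
$$
1+F(R)\leq\left(1+6R^{-\kappa/2}\right)\big(1+F(R^\kappa)\big)\qquad\mbox{for }R\geq R_0.
$$
Iterate along $R,R^\kappa,R^{\kappa^2},\dots$ until the argument falls below $R_0$.
The product of the factors is bounded uniformly in $R$, so $\sup F<\infty$.

The conditional means of $\xi_1,\dots,\xi_N$ thus sum to $O(R)$.
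By Azuma's inequality, $\sum_l\xi_l$ exceeds that sum by more than $R$ with probability at most $\exp(-R^2/(8N(R')^4))$.
This is negligible, because $N(R')^4=O(R^{1+3\kappa})$.
The result follows from \eqref{eq:E} and \eqref{eq:rounds}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:point}]
Let $R=|z|$ and $w=w(R)$, and start from the Bernoulli configuration.
For each $y$, the sum $\sum_bp_w(y,b)\eta_0(b)$ has mean $\mu-O(w^{-d/2})$, and its terms are independent and of size $O(w^{-d/2})$.
By Hoeffding's inequality and a union bound over $y$, the point $z$ is ready except with negligible probability.
Now apply Proposition~\ref{prop:cross}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
Let $C\geq1$ be as in Theorem~\ref{thm:point}, and set $v=1/(6C)$.
Let $\mathcal{H}_t$ be the event that every site of $B(0,3vt)$ is within distance $t^\kappa$ of $\A_{t/2}$.
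By Theorem~\ref{thm:point} and the Borel--Cantelli lemma, $\mathcal{H}_t$ almost surely holds for all large $t$.
Together with the upper bound from Section~\ref{sec:prelim}, this gives (i).

Let $t$ be a large integer; negligible now refers to the parameter $t$.
By \eqref{eq:exp}, two things hold up to time $t+1$, except with negligible probability.
Every label that starts in $B(0,2vt)$ stays within distance $t^{2/3}$ of its starting point.
No other label enters $B(0,3vt/2)$.

Condition on the process up to time $t/2$, and assume $\mathcal{H}_t$.
The interval $[t/2,t]$ contains at least $t^{3/4}$ disjoint intervals of length $t^{2\kappa}$.
Suppose a label lies in $B(0,3vt)$ at the start of one of them.
By the local central limit theorem, it lies on $\A_{t/2}$ at the end with probability at least $ct^{-\kappa d}=ct^{-1/2}$, and it is then not a free particle.
As $(1-ct^{-1/2})^{t^{3/4}}$ is negligible, every particle that starts in $B(0,2vt)$ is a ghost by time $t$, except with negligible probability.

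By the Borel--Cantelli lemma, these statements almost surely hold for all large integers $t$.
For $t'\in[t,t+1]$, no free particle then lies in $B(0,vt')$ at time $t'$, which is (ii).
Moreover, each particle that starts in $B(0,2vt)$ has added exactly one site, within distance $t^{2/3}$ of its starting point.
So $|\A_{t'}\cap B(0,vt')|-1$ lies between the initial numbers of particles in $B(0,vt'-t^{2/3})$ and in $B(0,vt'+t^{2/3})$.
The strong law of large numbers gives (iii).
\end{proof}

\appendix

\section{Appendix: Estimates for random walks}

The first lemma is a Chernoff bound for the labels.
Let $(V_t)_{0\leq t\leq\tau}$ be a deterministic, right-continuous family of finite sets that changes finitely many times.
Stop a path $X$ at $\zeta=\min(\tau,\inf\{t:X_t\notin V_t\})$.

\begin{lemma}
\label{lem:chernoff}
Let $\Phi(X)\in[0,M]$ be a measurable function of $(\zeta,X_{\zeta-},X_\zeta)$.
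Let $S\subset V_0$ be deterministic, and let $Z=\sum_{b\in S}\Phi(X^b)$.
For $\varepsilon\in(0,1]$,
$$
\PP\big(Z\leq(1-\varepsilon)\E Z\big)\leq\exp\left(-\frac{\varepsilon^2\,\E Z}{2M}\right).
$$
\end{lemma}

\begin{proof}
For $b\in S$, let $Q^b_t$ be the conditional expectation of $e^{-\varepsilon\Phi(X^b)/M}$ given the clocks up to time $t$.
These are bounded positive martingales of finite variation, and they jump only when a clock rings.
Until label $b$ is stopped, $Q^b_t=f_t(X^b_t)$ for a function $f$ that does not depend on $b$.
Afterwards $Q^b$ is constant.

Two of the martingales jump together only when two labels that have not been stopped are exchanged.
Their jumps are then opposite, and so have a non-positive product.
By integration by parts, $\prod_bQ^b_t$ is a supermartingale.
Hence, by convexity,
$$
\E e^{-\varepsilon Z/M}\leq\prod_{b\in S}\E e^{-\varepsilon\Phi(X^b)/M}\leq\exp\left(-(1-e^{-\varepsilon})\E Z/M\right).
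$$
We conclude by Markov's inequality, since $1-e^{-\varepsilon}\geq\varepsilon-\varepsilon^2/2$.
\end{proof}

The second lemma says that in high dimension, the chance of ever hitting a given site decays exponentially during the first $d/100$ steps of the walk.

\begin{lemma}
\label{lem:highd}
Let $d\geq100$ and $n=\lfloor d/100\rfloor$.
Let $(S_m)$ be discrete-time simple random walk on $\Z^d$ with any starting point, and let $q(y)$ be the probability of hitting a fixed site $x$ from $y$.
There is a universal $C$ such that
$$
\PP\left(q(S_m)>e^{-\min(m,n)}\mbox{ for some }m\geq0\right)\leq Cd^{-1/2}.
$$
\end{lemma}

\begin{proof}
Let $\phi=d^{-1}\sum_i\cos\vartheta_i$, where $\vartheta$ is uniform on $[-\pi,\pi]^d$.
We may write $\phi$ as an average of averages of five cosines.
By Jensen's inequality, $\E(1-|\phi|)^{-2}$ is then at most its value for $d=5$, which is finite.

A closed walk of length $2m$ admits a pairing of its steps into opposite pairs.
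Therefore $\E\phi^{2m}\leq(2m-1)!!\,(2d)^{-m}\leq(m/d)^m$.
By Fourier inversion and the Cauchy--Schwarz inequality, for a universal $C'$,
$$
\E q(S_m)\leq\sum_{l\geq m}\PP(S_l=x)\leq\E\frac{|\phi|^m}{1-|\phi|}\leq C'(m/d)^{m/2}.
$$
The process $q(S_m)$ is a non-negative supermartingale.
So for $1\leq m\leq n$,
$$
\PP\Big(\sup_{l\geq m}q(S_l)>e^{-m}\Big)\leq C'e^m(m/d)^{m/2}\leq10C'd^{-1/2}\sqrt m\,(e/10)^m.
$$
Summing over $m$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BY} I.~Benjamini and A.~Yadin. Diffusion limited aggregation on a cylinder. \emph{Comm. Math. Phys.} 279, 2008.

\bibitem{CPZ} Z.~Cai, E.~B. Procaccia and Y.~Zhang. Pool model: a mass preserving multi particle aggregation process. arXiv:2604.14851, 2026.

\bibitem{CS} L.~Chayes and G.~Swindle. Hydrodynamic limits for one-dimensional particle systems with moving boundaries. \emph{Ann. Probab.} 24, 1996.

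\bibitem{ENS} D.~Elboim, D.~Nam and A.~Sly. The critical one-dimensional multi-particle DLA. arXiv:2009.02761, 2020.

\bibitem{Feller} W.~Feller. \emph{An Introduction to Probability Theory and Its Applications}, Vol.~II. Wiley, second edition, 1971.

\bibitem{FS} T.~Finn and A.~Stauffer. Coexistence in competing first passage percolation with conversion. arXiv:2108.10559, 2021.

\bibitem{KS} H.~Kesten and V.~Sidoravicius. A problem in one-dimensional diffusion-limited aggregation (DLA) and positive recurrence of Markov chains. \emph{Ann. Probab.} 36, 2008.

\bibitem{LBG} G.~F. Lawler, M.~Bramson and D.~Griffeath. Internal diffusion limited aggregation. \emph{Ann. Probab.} 20, 1992.

\bibitem{Lig} T.~M. Liggett. \emph{Interacting Particle Systems}. Springer, 1985.

\bibitem{PWZ} E.~B. Procaccia, H.~Wang and Y.~Zhang. Percolative MDLA: phase transition and critical behaviour. arXiv:2610.19622, 2026.

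\bibitem{Rich} D.~Richardson. Random growth in a tessellation. \emph{Proc. Cambridge Philos. Soc.} 74, 1973.

\bibitem{RM} H.~B. Rosenstock and C.~L. Marquardt. Cluster formation in two-dimensional random walks: application to photolysis of silver halides. \emph{Phys. Rev. B} 22, 1980.

\bibitem{SS} V.~Sidoravicius and A.~Stauffer. Multi-particle diffusion limited aggregation. \emph{Invent. Math.} 218, 2019.

\bibitem{Sly} A.~Sly. On one-dimensional multi-particle diffusion limited aggregation. arXiv:1609.08107, 2016.

\bibitem{Voss} R.~F. Voss. Multiparticle fractal aggregation. \emph{J. Stat. Phys.} 36, 1984.

\end{thebibliography}

\end{document}
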